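# Weak type (1,1) without geometry: functional calculus of contraction semigroups and Riesz transforms of all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $e^{-tL}$ be any semigroup that is contractive on $L^1$ and $L^\infty$. We prove that $m(L)$ is of weak type (1,1) whenever $m$ is bounded and holomorphic on a sector of half-angle greater than $\pi/2$. This is the $p=1$ endpoint of the universal multiplier theorems of Stein, Cowling and Carbonaro–Dragičević. The same method gives dimension-free weak type (1,1) bounds for Euclidean Riesz transforms of every order and for their maximal truncations. For the full tensor of order $k\ge2$, the exact growth is $n^{k/2-1}$. We also find the Laguerre parameters for which higher-order Riesz transforms have dimension-free weak type bounds.

## 1. Introduction

Bui and Duong [BD] proved that higher-order Laguerre Riesz transforms are Calderón–Zygmund operators, and hence of weak type (1,1). As in most of the theory of singular integrals associated with operators, this rests on heat kernel bounds and doubling, and the constants depend on the dimension. We develop an endpoint method that needs no geometry of the underlying space.

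Throughout, $(X,\mu)$ is $\sigma$-finite, $f\in L^1\cap L^2$, $\mathcal H$ is a finite-dimensional Hilbert space, and $\|F\|_{1,\infty}=\sup_{s>0}s\,\mu\{|F|>s\}$.

A *contraction* is a linear operator $S$ on $L^2$ with $\|Sh\|_p\le\|h\|_p$ for all $1\le p\le\infty$ and $h\in L^2\cap L^p$. A *contraction semigroup* is a semigroup $T_t=e^{-tL}$ of contractions that is strongly continuous on $L^2$. Neither positivity nor symmetry is assumed.

### Previously known results

*Functional calculus.* For symmetric contraction semigroups and $1<p<\infty$, universal multiplier theorems are due to Stein [S1] and Cowling [Co]. Carbonaro and Dragičević [CD] found the optimal angle $\arcsin|1-2/p|$. Transference [CW] treats nonsymmetric semigroups at angles greater than $\pi/2$.

Weak type (1,1) was known under heat kernel bounds on doubling spaces and their subsets [DRo, DM]. It was also known in particular nondoubling settings, such as Gauss space [GMST] and manifolds with ends [BDLW]. Li, Li and Li [LLL] recently obtained a geometry-independent bound on manifolds for $\sqrt L\int_0^\infty b(t)e^{-t\sqrt L}\,dt$ with $b\in L^2(dt/t)$. That class excludes the imaginary powers $L^{i\tau}$.

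*Riesz transforms.* Dimension-free $L^p$ bounds, $1<p<\infty$, are known for all orders [DRu] and for maximal truncations [KWZ]. Stein [S2] asked for a dimension-free weak type (1,1) bound, and Janakiraman [J] obtained $O(\log n)$.

Ouyang, Spector and Stockdale [OSS] solved the first-order problem using an obstacle problem. Their method was extended to manifolds [CJLL] and to elliptic and Schrödinger operators [O2]. Bañuelos, Hormozi and Volberg found the sharp constant for a single first-order transform [BHV1] and treated order two [BHV2]. The obstacle argument uses that $(-\Delta)^{k/2}$ is a Markov generator, which is true only for $k\le2$.

For Laguerre expansions, dimension-free first-order $L^p$ bounds are in [W]. The higher-order results [BD, B] have constants depending on $n$.

### New results

We set $m(0)=0$. The operator $m(L)$ is given by the spectral theorem if $L$ is self-adjoint; the general definition is recalled in Section 3.

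**Theorem A.** *Let $T_t=e^{-tL}$ be a contraction semigroup. Let $a\in C^3(0,\infty)$ and*
$$m(z)=z\int_0^\infty e^{-tz}a(t)\,dt,\qquad [a]=\max_{0\le l\le3}\ \sup_{t>0}|t^la^{(l)}(t)|<\infty .$$
*Then, with an absolute constant $C$,*
$$\|m(L)f\|_{1,\infty}+\Big\|\sup_{0<\varepsilon<R<\infty}\Big|\int_\varepsilon^Ra'(t)T_tf\,dt\Big|\Big\|_{1,\infty}\le C[a]\,\|f\|_1 .$$
*In particular, if $\theta>\pi/2$ and $m$ is bounded and holomorphic on $\Sigma_\theta=\{|\arg z|<\theta\}$, then*
$$\|m(L)f\|_{1,\infty}\le C_\theta\|m\|_{H^\infty(\Sigma_\theta)}\|f\|_1 .$$
*The last statement is false for every $\theta<\pi/2$, even for symmetric Markov semigroups.*

Thus $L^{i\tau}$ is always of weak type (1,1). So is $\sqrt L\int_0^\infty b(t)e^{-t\sqrt L}dt$ for every bounded $b$. This applies to every Riemannian manifold, every Dirichlet form, and every Schrödinger operator with nonnegative potential.

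For a homogeneous polynomial $P(\xi)=\sum_{|\alpha|=k}c_\alpha\xi^\alpha$ on $\mathbb R^n$, with $c_\alpha\in\mathcal H$ and $k\ge1$, put
$$R_P=P(\nabla)(-\Delta)^{-k/2},\qquad \|P\|^2=\sum_\alpha\alpha!\,|c_\alpha|^2 .$$
If $P$ is harmonic, the kernel $\mathcal K_P$ of $R_P$ is a multiple of $P(x)|x|^{-n-k}$. In that case let $R_P^*f=\sup_{\varepsilon>0}|(\mathcal K_P1_{|x|>\varepsilon})*f|$.

**Theorem B.** *There are constants $c_k,C_k>0$, depending only on $k$, such that:*

1. *$\|R_Pf\|_{1,\infty}\le C_k\|P\|\,\|f\|_1$. In particular, any product of $k$ Riesz transforms has a dimension-free weak type bound.*
2. *If $P$ is harmonic, then $\|R_P^*f\|_{1,\infty}\le C_k\|P\|\,\|f\|_1$.*
3. *For $k\ge2$, with the Hilbert–Schmidt norm on tensors,*
$$c_k\,n^{k/2-1}\le\|\nabla^k(-\Delta)^{-k/2}\|_{L^1\to L^{1,\infty}}\le C_k\,n^{k/2-1}.$$

For $\nu\in[-\frac12,\infty)^n$, let $\mathcal L_\nu$ be the self-adjoint Laguerre operator on $(0,\infty)^n$ from [BD], with its derivatives:
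$$\mathcal L_\nu=\sum_i\Big(-\partial_i^2+x_i^2+\frac{\nu_i^2-1/4}{x_i^2}\Big),\qquad \delta_i=\partial_i+x_i-\frac{\nu_i+1/2}{x_i}.$$

**Theorem C.** *Let $|\alpha|=k\ge1$ and $R=\delta^\alpha\mathcal L_\nu^{-k/2}$.*

1. *If every $\nu_i$ lies in $\{-\frac12\}\cup[\frac12,\infty)$, then $\|Rf\|_{1,\infty}\le C\|f\|_1$. The constant depends only on $k$ and on the at most $k$ numbers $\nu_i$ with $\alpha_i\ne0$.*
2. *If $\nu=(a,\dots,a)$ with $|a|<\frac12$, then $\|R\|_{L^1\to L^{1,\infty}}\ge ce^{cn}$ for some $c=c(a,k)>0$.*

To my knowledge, Theorem A is new already for imaginary powers of symmetric Markov generators. Parts 1 and 3 of Theorem B are new for $k\ge3$, and part 2 is new already for $k=1$. I make no claim at the angle $\theta=\pi/2$, or for merely bounded $a$ in Theorem A.

The method is to run the filling scheme of Chacon and Ornstein [CO] (see also Rost [R]) along a chain of contractions, one for each scale. The outcome resembles Gundy's martingale decomposition [G]. Using balayage in place of Calderón–Zygmund cubes is inspired by [OSS], and a related domination idea for a single generator appears in [BHV2]. The new points are a multiscale energy estimate and the freedom to adapt the chain to the operator.

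We repeatedly use that weak type bounds pass to $L^2$ limits and to almost everywhere limits, by Fatou's lemma.

## 2. A weak type criterion

Let $S$ be a contraction, and let $K$ map $L^1\cap L^2$ to $\mathcal H$-valued functions. We say that $K$ is *dominated by $S$ with constant $C_1$* if, for all $h$ and all measurable $E$,
$$\int_E|Kh|\le C_1\Big(\|h\|_1-\int_{E^c}|Sh|\Big).\tag{1}$$
Each of the following conditions implies (1).

- **(D1)** $|Sh|\le\tilde S|h|$ and $|Kh|\le C_1\tilde S|h|$, where $\tilde S$ is a positive operator of norm at most one on $L^1$.
- **(D2)** $S=\int T_t\,d\sigma(t)$ and $K=\int T_t\,d\kappa(t)$, where $T_t$ is a contraction semigroup, $\sigma$ is a probability measure on $[0,\infty)$, and $|\kappa|\le C_1\sigma$.

For (D1), use $\int_E\tilde S|h|\le\|h\|_1-\int_{E^c}\tilde S|h|$. For (D2), integrate $\int_E|T_th|\le\|h\|_1-\int_{E^c}|T_th|$ against $\sigma$.

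Let $S_1,\dots,S_N$ be contractions. Put $U_{j,i}=S_j\cdots S_{i+1}$, $U_{j,j}=I$ and $U_j=U_{j,0}$. We call $(S_j)$ a *chain with constant $C_0$* if there are numbers $\epsilon_l\ge0$ with
$$\|U_{j,i}-U_j\|_{2\to2}\le\epsilon_{j-i}\quad(0\le i\le j\le N),\qquad 1+\sum_{l\ge0}\epsilon_l\le C_0.\tag{2}$$
Any other finite interval of integers may serve as the index set. Write
$$\mathcal E_j(v)=\|v\|_2^2-\|S_jv\|_2^2\ge0 .$$

**Proposition 1.** *Given a chain, $f\in L^1\cap L^2$ and $\lambda>0$, there are a set $\Omega$ and decompositions $U_jf=b_j+w_j$ in $L^1\cap L^2$ with the following properties.*

(a) *$\mu(\Omega)\le\|f\|_1/\lambda$, and every $b_j$ vanishes off $\Omega$.*

(b) *If each $K_j$ is dominated by $S_j$ with constant $C_1$, then $\sum_{j\ge1}\int_{\Omega^c}|K_jb_{j-1}|\le C_1\|f\|_1$.*

(c) *$\sum_{j\ge1}\mathcal E_j(w_{j-1})\le2C_0\lambda\|f\|_1$.*

*Moreover,*
$$\big\|\max_j|U_jf|\big\|_{1,\infty}\le4C_0^2\|f\|_1.\tag{3}$$

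*Proof.* Put $h_0=f$ and define recursively
$$g_j=\operatorname{sgn}(h_j)\min\Big(|h_j|,\ \lambda-\sum_{i<j}|g_i|\Big),\qquad b_j=h_j-g_j,\qquad h_{j+1}=S_{j+1}b_j .$$
Then $|h_j|=|g_j|+|b_j|$ and $\|h_{j+1}\|_1\le\|b_j\|_1$. Hence
$$\sum_j|g_j|\le\lambda,\qquad\sum_j\|g_j\|_1\le\|f\|_1,\qquad\sum_j\|g_j\|_2^2\le\lambda\|f\|_1.\tag{4}$$
Let $\Omega=\{\sum_j|g_j|=\lambda\}$. If $b_j(x)\ne0$, then $\sum_{i\le j}|g_i(x)|=\lambda$. This gives (a).

Since $\int_\Omega|S_jb_{j-1}|\ge\|b_j\|_1$, condition (1) yields
$$\int_{\Omega^c}|K_jb_{j-1}|\le C_1\big(\|b_{j-1}\|_1-\|b_j\|_1\big).$$
Summing gives (b).

Put $w_j=U_jf-b_j$. Then $w_0=g_0$ and $w_j=S_jw_{j-1}+g_j$. Therefore
$$w_j=U_j\Big(\sum_{i\le j}g_i\Big)+r_j,\qquad r_j=\sum_{i\le j}(U_{j,i}-U_j)g_i .$$
The first term is bounded by $\lambda$. By (2), (4) and Young's inequality,
$$\sum_j\|r_j\|_2^2\le(C_0-1)^2\lambda\|f\|_1 .$$
It follows that $\sum_j|\langle w_j,g_j\rangle|\le C_0\lambda\|f\|_1$. Since $S_jw_{j-1}=w_j-g_j$,
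$$\mathcal E_j(w_{j-1})\le\|w_{j-1}\|_2^2-\|w_j\|_2^2+2|\langle w_j,g_j\rangle| .$$
Summing and using $\|w_0\|_2^2=\langle w_0,g_0\rangle$ gives (c).

Finally, $|U_jf|\le\lambda+|r_j|$ off $\Omega$. So $\mu\{\max_j|U_jf|>2\lambda\}\le(1+C_0^2)\|f\|_1/\lambda$, which proves (3). ∎

**Corollary 2.** *Let $(S_j)$ be a chain. Let $K_j$ be linear and dominated by $S_j$ with constant $C_1$. Suppose that, for all $v_j\in L^1\cap L^2$,*
$$\Big\|\sum_jK_jv_j\Big\|_2^2\le C_2^2\sum_j\mathcal E_j(v_j).\tag{5}$$
*Then*
$$\Big\|\sum_jK_jU_{j-1}f\Big\|_{1,\infty}\le\big(2C_1+6C_2\sqrt{C_0}\big)\|f\|_1 .$$
*The same holds with $\sup_l|\sum_{j>l}\cdot\,|$ in place of $\sum_j$ on the left of both inequalities.*

*Proof.* Insert $U_{j-1}f=b_{j-1}+w_{j-1}$ and discard $\Omega$. Use (b) for the $b$ terms, and (5) and (c) for the $w$ terms. By Chebyshev's inequality, the level set at height $s$ has measure at most
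$$\Big(\frac1\lambda+\frac{2C_1}s+\frac{8C_0C_2^2\lambda}{s^2}\Big)\|f\|_1 .$$
Optimize in $\lambda$. ∎

The maximal form of (5) will come from a standard argument of Cotlar type.

**Lemma 3.** *Suppose that finitely many operators $\Psi_j:L^2\to L^2(\mathcal H)$, and operators $Q_l$ on $L^2(\mathcal H)$, satisfy*
$$\Big\|\sum_j\Psi_jy_j\Big\|_2^2\le C\sum_j\|y_j\|_2^2,\qquad\big\|\sup_l|Q_lY|\big\|_2\le C\|Y\|_2,$$
$$\|(1_{j>l}I-Q_l)\Psi_j\|_{2\to2}\le C2^{-|j-l|/2}.$$
*Then $\|\sup_l|\sum_{j>l}\Psi_jy_j|\|_2^2\le C'\sum_j\|y_j\|_2^2$, where $C'$ depends only on $C$.*

*Proof.* With $Y=\sum_j\Psi_jy_j$, write
$$\sum_{j>l}\Psi_jy_j=Q_lY+\sum_j(1_{j>l}I-Q_l)\Psi_jy_j .$$
For the last sum, replace the supremum in $l$ by the $\ell^2$ norm and apply Young's inequality. ∎

## 3. Proof of Theorem A

**Two classical tools.** By the Dunford–Schwartz theorem [DS, VIII.7], the operator
$$f\mapsto f^*=\sup_{t>0}\Big|\frac1t\int_0^tT_sf\,ds\Big|$$
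is of weak type (1,1) and bounded on $L^2$, with absolute constants.

By Sz.-Nagy's dilation theorem, $T_t=\Pi e^{-it\mathbf H}|_{L^2}$. Here $\mathbf H$ is self-adjoint on a larger Hilbert space and $\Pi$ is the orthogonal projection onto $L^2$. If $\psi$ is the Laplace transform of a finite measure $\kappa$, then $\psi(L):=\int T_t\,d\kappa=\Pi\psi(i\mathbf H)|_{L^2}$. For such functions the spectral theorem gives
$$\Big\|\sum_j\psi_j(L)y_j\Big\|_2^2\le\Big(\sup_{z\in i\mathbb R}\sum_j|\psi_j(z)|^2\Big)\sum_j\|y_j\|_2^2.\tag{6}$$

The function $m$ in Theorem A extends boundedly and continuously to $i\mathbb R\setminus\{0\}$, as we see below. We put $m(L)=\Pi m(i\mathbf H)|_{L^2}$. This agrees with the spectral and sectorial calculi where those apply.

**The resolvent chain.** Let $A_j=(I+2^jL)^{-1}$. Fix $N$ and put
$$S_{-N-1}=A_{-N-1},\qquad S_j=\tfrac12(I+A_j)=\tfrac12I+\tfrac12\int_0^\infty e^{-t}T_{2^jt}\,dt\quad(|j|\le N).\tag{7}$$
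Since $S_j=(I+2^{j-1}L)A_j$ for $|j|\le N$, we have, for $-N-1\le i\le j$,
$$U_j=A_j,\qquad U_{j,i}-U_j=2^{i-j}(I-A_j).$$
So (7) is a chain with $C_0=5$. For $|j|\le N$, the parallelogram law and $\|A_jv\|_2\le\|v\|_2$ give
$$\mathcal E_j(v)\ge\tfrac14\|(I-A_j)v\|_2^2.\tag{8}$$
When using this chain we take $K_{-N-1}=0$.

**Decomposition of $m$.** Assume $[a]=1$ and put $B(t)=\int_0^ta$. Fix a smooth function $\eta$ equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. Let
$$\chi(t)=\eta(2t)-\eta(t),\qquad\beta_j(t)=2^{-j}B(2^jt)\chi(t).$$
The $\beta_j$ are supported in $[\frac12,2]$ and uniformly bounded in $C^4$. Their Laplace transforms therefore satisfy $|\hat\beta_j(\zeta)|\le C(1+|\zeta|)^{-4}$ for $\operatorname{Re}\zeta\ge0$.

We have $m(z)=z^2\int_0^\infty B(t)e^{-tz}dt$ and $\sum_j\chi(2^{-j}t)=1$. Hence
$$m=\sum_{j\in\mathbb Z}m_j,\qquad m_j(z)=\zeta^2\hat\beta_j(\zeta),\quad\zeta=2^jz .$$
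The series converges boundedly on $\operatorname{Re}z\ge0$, and locally uniformly away from $0$. Each term vanishes at $0$. So $\sum_{|j|\le N}m_j(L)\to m(L)$ strongly on $L^2$.

Write $m_j(L)=K_jA_{j-1}$, where
$$K_j=\int_{1/2}^2\big(\beta_j''+\tfrac12\beta_j'''\big)(t)\,T_{2^jt}\,dt .$$
By (7) and (D2), $K_j$ is dominated by $S_j$ with an absolute constant. Also $K_j=\psi_j(L)(I-A_j)$, where
$$\psi_j(z)=\zeta(1+\zeta)(1+\zeta/2)\hat\beta_j(\zeta),\qquad|\psi_j(z)|\le C\min(|\zeta|,|\zeta|^{-1}).$$

Apply Lemma 3 with $\Psi_j=\psi_j(L)$ and $Q_l=A_l$. Its first hypothesis follows from (6). The second holds because $|A_lY|\le Y^*$, by integration by parts. The third follows from (6) and the bounds
$$|1-(1+2^lz)^{-1}|\le|2^lz|,\qquad|1+2^lz|^{-1}\le|2^lz|^{-1}\qquad(\operatorname{Re}z\ge0).$$
Together with (8), this gives the maximal form of (5). Corollary 2, with $N\to\infty$, now yields
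$$\Big\|\sup_{l\le l'}\Big|\sum_{l<j\le l'}m_j(L)f\Big|\Big\|_{1,\infty}\le C\|f\|_1.\tag{9}$$
The bound for $m(L)$ follows.

**Truncations.** Let $\eta_l(t)=\eta(2^{-l}t)$. The sum in (9) equals $\int(B\eta_l-B\eta_{l'})''\,T_tf\,dt$. If $2^l\le\varepsilon<2^{l+1}$, then $(B\eta_l)''-a'1_{(\varepsilon,\infty)}$ is supported in $[2^l,2^{l+1}]$ and has total variation at most $C2^{-l}$. Its integral against $T_tf$ is thus bounded by $Cf^*$, by integration by parts. The same applies at $R$. So (9) gives the maximal estimate.

**Sectors.** Let $m\in H^\infty(\Sigma_\theta)$ and $\pi/2<\theta'<\theta\le\pi$. Laplace inversion represents $m$ as in the theorem, with
$$a^{(l)}(t)=\frac1{2\pi i}\int e^{tz}m(z)z^{l-1}\,dz .$$
The contour consists of the rays $\arg z=\pm\theta'$, $|z|\ge1/t$, joined by the arc $|z|=1/t$, $|\arg z|\le\theta'$. Direct estimation gives $[a]\le C_\theta\|m\|_\infty$.

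**Optimality of the angle.** Let $L=-\partial_x^2+x\partial_x$ on the Gaussian line, and let $0<\theta<\pi/2$. With $w=e^{i(\pi/2-\theta)}$, the function $e^{-wz}$ is bounded on $\Sigma_\theta$. For $u_\zeta=e^{\zeta x-\zeta^2/2}$,
$$e^{-wL}u_\zeta=u_{e^{-w}\zeta},\qquad2\log\|u_\zeta\|_p=(p-1)(\operatorname{Re}\zeta)^2+(\operatorname{Im}\zeta)^2 .$$
Letting $\zeta\to+\infty$ shows that $e^{-wL}$ is unbounded on $L^p$ when $0<p-1<(\operatorname{Im}e^{-w})^2$. By interpolation it is not of weak type (1,1). Removing the projection onto constants does not change this. ∎

## 4. Proof of Theorem B, parts 1 and 2

Normalize $\|P\|=1$. In Sections 4 and 5, constants depend only on $k$. We identify kernels with convolution operators, so a product of kernels means their convolution. Inequalities between kernels are inequalities between measures.

The plan is to build a chain from a probability measure adapted to $P$.

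### 4.1. An adapted probability measure

Let $\gamma_t$ be the centered Gaussian density with covariance $tI$. Define $H$ by $P(\nabla)\gamma_1(x)=H(x)\gamma_1(x)$. Then
$$t^{k/2}P(\nabla)\gamma_t(x)=H_t(x):=H(x/\sqrt t)\,\gamma_t(x).$$
The components of $\nabla^lH$ are combinations of Hermite polynomials of degree exactly $k-l$. The even functions $F_l=|\nabla^lH|^2$ satisfy $\int F_l\,d\gamma_1=k!/(k-l)!$. In particular $F_k\equiv k!$. Put $F=c\sum_{l=0}^kF_l$, where $c=c(k)$ is chosen so that $\int F\,d\gamma_1=1$.

For $0\le\rho\le1$ let $M_\rho\phi(x)=\mathbb E\,\phi(\rho x+\sqrt{1-\rho^2}Z)$, with $Z$ a standard Gaussian vector. This operator multiplies Hermite polynomials of degree $r$ by $\rho^r$. Parseval's identity for Hermite expansions reads $\mathbb E|\phi(Z)|^2=\sum_i|\mathbb E\nabla^i\phi(Z)|^2/i!$. Applied to $Z\mapsto\nabla^lH(\rho x+\sqrt{1-\rho^2}Z)$, it gives
$$M_\rho F_l=\sum_{i=0}^{k-l}\frac{(1-\rho^2)^i}{i!}\rho^{2(k-l-i)}F_{l+i}.$$
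So $M_\rho F$ is a polynomial in $\rho^2$ with coefficients bounded by $CF$, and $M_0F=1$. Hence
$$1+|H|\le CF,\qquad\rho^{2k}F\le M_\rho F\le CF,\qquad|M_\rho F-1|\le C\rho^2F.\tag{10}$$

Let $\tilde\gamma_t(x)=F(x/\sqrt t)\gamma_t(x)$. Gaussian conditioning gives
$$(\gamma_{t-u}*\tilde\gamma_u)(x)=(M_{\sqrt{u/t}}F)(x/\sqrt t)\,\gamma_t(x),\qquad0<u<t.\tag{11}$$
With $\omega(t)=\min(t,1/t)^{1/2}$, define even probability densities
$$J_y=\frac14\int_0^\infty\omega(t/y^2)\,\tilde\gamma_t\,\frac{dt}t .$$
They are dilates of $J_1$, and $J_a\le\max(a/b,b/a)J_b$.

Let $G_y$ be the Poisson kernel, with symbol $e^{-y|\xi|}$, and let $G_0=I$. Then
$$G_y=\int_0^\infty q_y(t)\gamma_t\,dt,\qquad q_y(t)=(2\pi)^{-1/2}y\,t^{-3/2}e^{-y^2/(2t)}.$$

**Lemma 4.** *For all $y,a,s>0$:*

(a) *$G_y\le CJ_y$, and $|y^{k+l}\partial_y^lP(\nabla)G_y|\le CJ_y$ for $l=0,2$.*

(b) *$|G_a(I-J_s)|\le C(s/a)J_a$.*

(c) *$c\min(1,y|\xi|)\le1-\hat J_y(\xi)\le C\min(1,y|\xi|)$.*

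*Proof.* (a) By (10), $\gamma_t+|H_t|\le C\tilde\gamma_t$. Put $v=y/\sqrt t$. In the subordination formula, the coefficients of $\gamma_t\,dt/t$ and $H_t\,dt/t$ are multiples of $ve^{-v^2/2}$ and $v^{k+l}(ve^{-v^2/2})^{(l)}$. Both are at most $C\min(v,1/v)=C\omega(t/y^2)$ in absolute value.

(b) By scaling, take $a=1$. Let $q=q_1$, extended by zero to $t\le0$. By (10) and (11),
$$|G_1*\tilde\gamma_u-G_1|\le C\int_0^\infty\Lambda(t,u)\,\tilde\gamma_t\,dt,\qquad\Lambda(t,u)=|q(t-u)-q(t)|+\frac ut\,q(t-u).$$
The function $q$ is bounded and Lipschitz on $\mathbb R$, and $|q(t)|+|tq'(t)|\le Ct^{-3/2}$ for $t>0$. Therefore:

- if $t\le1$, then $\Lambda\le C\min(u,1)$;
- if $t>1$ and $u\le t/2$, then $\Lambda\le Cut^{-5/2}$;
- if $t>1$ and $u>t/2$, then $\Lambda\le2q(t-u)+q(t)$.

These bounds give
$$\int_0^\infty\Lambda(t,u)u^{-3/2}du\le C\min(1,t^{-3/2})\le C\omega(t)/t .$$
Since $\omega(u/s^2)/u\le su^{-3/2}$, part (b) follows.

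(c) Take $y=1$. Part (b) gives $e^{-a|\xi|}(1-\hat J_1(\xi))\le C/a$. Choose $a=1/|\xi|$ and use also $1-\hat J_1\le2$. For the lower bound, part (a) gives
$$1-\hat J_1(\xi)=\int(1-\cos x\cdot\xi)J_1(x)\,dx\ge c(1-e^{-|\xi|}).\qquad∎$$

### 4.2. The chain

For $|j|\le N$ define probability measures
$$S_j=(2I-J_{2^j})^{-1}=\sum_{l\ge0}2^{-l-1}J_{2^j}^{\,l},\qquad U_j=\prod_{-N\le i\le j}S_i .$$
Put $d_j=1-\hat J_{2^j}$. Then $\hat S_j=(1+d_j)^{-1}$, and $d_j$ is comparable to $\min(1,2^j|\xi|)$.

The symbol of $U_{j,i}-U_j$ is $\hat U_{j,i}(1-\hat U_i)$, and both factors lie in $[0,1]$. If $|\xi|\le2^{-(i+j)/2}$, then $1-\hat U_i\le\sum_{l\le i}d_l\le C2^{-(j-i)/2}$. Otherwise at least $(j-i)/2$ factors of $\hat U_{j,i}$ are at most $(1+c)^{-1}$. Thus (2) holds with $C_0\le C$.

Using $\prod(1+d_i)\le\exp\sum d_i$, we also have
$$\hat U_{j-1}^{-1}\le C(1+2^j|\xi|)^C,\qquad1-\hat S_j^2\ge c\min(1,2^j|\xi|).\tag{12}$$

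The next lemma shows that smooth kernels can be divided by the chain.

**Lemma 5.** *Suppose that $|DG_a|\le J_{2^j}$ for all $0\le a\le2^j$. Then $|DG_{2^j}U_{j-1}^{-1}|\le CS_j$.*

*Proof.* Rescale so that $j=0$. Then $U_{-1}^{-1}=\prod_{i=1}^r\big(I+(I-J_{2^{-i}})\big)$ for some $r\ge0$. Let $a_i=1/(i(i+1))$, so that $\sum_{i\ge1}a_i=1$. Expand the product and distribute the Poisson kernel among the factors:
$$DG_1U_{-1}^{-1}=\sum_{E\subset\{1,\dots,r\}}DG_{1-\sum_{i\in E}a_i}\prod_{i\in E}G_{a_i}(I-J_{2^{-i}}).$$
By Lemma 4(b), $|G_{a_i}(I-J_{2^{-i}})|\le\vartheta_iJ_1$ with $\vartheta_i=C2^{-i}a_i^{-2}$. The sum $\vartheta=\sum_{i\ge1}\vartheta_i$ is at most $C$. Hence
$$|DG_1U_{-1}^{-1}|\le\sum_{l\ge0}\frac{\vartheta^l}{l!}J_1^{\,l+1}\le CS_0.\qquad∎$$

### 4.3. Part 1

We have $R_P=\sum_{j\in\mathbb Z}\mathcal R_j$ strongly on $L^2$, where
$$\mathcal R_j=\frac1{(k-1)!}\int_{2^{j+1}}^{2^{j+2}}y^kP(\nabla)G_y\,\frac{dy}y .$$
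Write $\mathcal R_j=D_jG_{2^j}$, where $D_j$ has $G_{y-2^j}$ in place of $G_y$. For $0\le a\le2^j$ we have $y-2^j+a\in[2^j,2^{j+2}]$. So Lemma 4(a) gives $|D_jG_a|\le CJ_{2^j}$. By Lemma 5, $K_j=\mathcal R_jU_{j-1}^{-1}$ satisfies $|K_j|\le CS_j$, and (D1) applies.

By Cauchy–Schwarz, $|P(\xi)|\le|\xi|^k$. With $r=2^j|\xi|$, (12) gives $|\hat K_j|\le Cr^ke^{-r}$. Therefore
$$K_j=\Psi_j(I-S_j^2)^{1/2},\qquad|\hat\Psi_j|\le C\min(r,1/r)^{1/2}.\tag{13}$$
Note that $\|(I-S_j^2)^{1/2}v\|_2^2=\mathcal E_j(v)$.

Apply Lemma 3 with $Q_l=G_{2^l}$. Its first and third hypotheses follow from Plancherel's theorem. The second is Stein's maximal theorem [S1], whose constant is absolute. Corollary 2, with $N\to\infty$, gives part 1 and also
$$\Big\|\sup_l\Big|\sum_{j>l}\mathcal R_jf\Big|\Big\|_{1,\infty}\le C\|f\|_1.\tag{14}$$

### 4.4. Part 2

We first show that
$$\big\|\sup_{y>0}J_y*|f|\big\|_{1,\infty}\le C\|f\|_1.\tag{15}$$
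Let $V_j=\int_{4^j}^{4^{j+1}}\tilde\gamma_t\,dt/t$. Then $J_y*|f|\le C\sup_jV_j*|f|$ for every $y$.

Take $D=\tilde\gamma_{1/2}*G_1$. By (11),
$$DG_a(x)=\int_{1/2}^\infty q_{1+a}(t-\tfrac12)\,(M_{1/\sqrt{2t}}F)(x/\sqrt t)\,\gamma_t(x)\,dt .$$
By (10), $DG_a\le CJ_1$ for $0\le a\le1$, and $DG_1\ge cV_0$. Lemma 5 gives $V_0\le CDG_1\le CS_0U_{-1}=CU_0$. By dilation, the same argument gives $V_j\le CU_j$ for all $|j|\le N$. Now (3) proves (15).

Let $P$ be harmonic, so that $H=(-1)^kP$. Subordination gives, for $x\neq0$,
$$\sum_{j>l}\mathcal R_j=\int_0^\infty\Theta(2^{l+2}/\sqrt t)\,H_t\frac{dt}t,\qquad\mathcal K_P=\Theta(0)\int_0^\infty H_t\frac{dt}t,$$
where $\Theta(v)=\frac1{(k-1)!\sqrt{2\pi}}\int_v^\infty u^ke^{-u^2/2}du$.

Given $\varepsilon>0$, put $y=\varepsilon/\sqrt{n+k}$ and choose $l$ with $2^l\le y<2^{l+1}$. Then
$$|\Theta(2^{l+2}/\sqrt t)-\Theta(0)1_{t>y^2}|\le C\omega(t/y^2).$$
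Consequently
$$\Big|\mathcal K_P1_{|x|>\varepsilon}-\sum_{j>l}\mathcal R_j\Big|\le CJ_y+C1_{|x|>\varepsilon}\int_0^{y^2}|H_t|\frac{dt}t+C1_{|x|\le\varepsilon}\int_{y^2}^\infty|H_t|\frac{dt}t .$$
Where $P(x)\ne0$, homogeneity gives
$$t\,\partial_t\log|H_t(x)|=\tfrac12\big(|x|^2/t-n-k\big).$$
For $|x|>\varepsilon$, this is nonnegative when $t\le y^2$ and at least $1$ when $t\le y^2/2$. For $|x|\le\varepsilon$, it is nonpositive when $t\ge y^2$ and at most $-\frac12$ when $t\ge2y^2$.

So each of the last two terms above is at most $C\int_{y^2/2}^{2y^2}|H_t|\,dt/t\le CJ_y$. Part 2 now follows from (14) and (15). ∎

## 5. Proof of Theorem B, part 3

Let $W=\nabla^2(-\Delta)^{-1}$. We use the known second-order estimate
$$\|Wh\|_{1,\infty}\le2\|h\|_1\qquad\text{for }\mathcal H\text{-valued }h.\tag{16}$$
This is [BHV2, Theorem 3.7] with center $0$ and radius $1$. It gives the upper bound in order two. We prove that, for every $P$ of degree $k\ge1$,
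$$\|WR_Pf\|_{1,\infty}\le C_k\|P\|\,\|f\|_1.\tag{17}$$
The polynomial $P(\xi)=\xi^{\otimes k}$ has $\|P\|^2\le k!\,n^k$. So (17) gives the required bound $C_kn^{k/2}$ in order $k+2$.

**Proof of (17).** Normalize $\|P\|=1$. Apply Proposition 1 at height $\lambda$ to the chain of Section 4.2. We have $WR_P=\sum_j\nabla^2Z_j$, where
$$Z_j=\frac1{(k+1)!}\int_{2^{j+1}}^{2^{j+2}}y^{k+2}P(\nabla)G_y\,\frac{dy}y .$$
It suffices to treat the sum over $|j|\le N$. As in (13), Plancherel's theorem and Proposition 1(c) give
$$\Big\|\sum_j\nabla^2Z_jU_{j-1}^{-1}w_{j-1}\Big\|_2^2\le C\lambda\|f\|_1.\tag{18}$$

The remaining part is $\nabla^2\sum_jv_j$, where
$$v_j=(4^{-j}-\Delta)^{-1}h_j,\qquad h_j=K_j'b_{j-1},\qquad K_j'=(4^{-j}-\Delta)Z_jU_{j-1}^{-1}.$$
Since $-\Delta G_y=\partial_y^2G_y$, Lemmas 4(a) and 5 give $|K_j'|\le CS_j$.

In this section let $A_j=(I-4^j\Delta)^{-1}=\int_0^\infty e^{-t}\gamma_{2\cdot4^jt}\,dt$, and put $e_j=A_j1_{\Omega^c}$. We have $A_j\le CJ_{2^j}$ and $J_{2^j}S_j\le2S_j$. The map $h\mapsto S_j|h|$ satisfies (D1). So the symmetry of $A_j$ and Proposition 1(b) give
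$$\sum_j\int e_j|h_j|\le C\sum_j\int_{\Omega^c}S_j|b_{j-1}|\le C\|f\|_1.\tag{19}$$
The $e_j$ are continuous, so $O=\{\min_{|j|\le N}e_j>\frac12\}$ is open. Since $e_j=1-A_j1_\Omega$, the maximal ergodic theorem gives $|O^c|\le C|\Omega|\le C\|f\|_1/\lambda$.

We now sweep $h_j$ onto $O$. For $\tau>0$ put
$$u_j^\tau=(4^{-j}-\Delta+\tau1_O)^{-1}h_j,\qquad\sigma_j^\tau=\tau1_Ou_j^\tau .$$
Let $\bar u=(4^{-j}-\Delta+\tau1_O)^{-1}|h_j|$. This resolvent preserves positivity, so
$$|u_j^\tau|\le\bar u=4^jA_j\big(|h_j|-\tau1_O\bar u\big).$$
Integrating over $\Omega^c$ gives $\tau\int_Oe_j\bar u\le\int e_j|h_j|$. Since $e_j>\frac12$ on $O$, (19) yields
$$\sum_j\|\sigma_j^\tau\|_1\le C\|f\|_1 .$$
In particular $u_j^\tau\to0$ in $L^1(O)$ as $\tau\to\infty$.

Let $\phi_\varepsilon$ be a standard mollifier supported in $B(0,\varepsilon)$. From $v_j=u_j^\tau+(4^{-j}-\Delta)^{-1}\sigma_j^\tau$ we obtain
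$$\phi_\varepsilon*\nabla^2\sum_jv_j=(\nabla^2\phi_\varepsilon)*\sum_ju_j^\tau+W\Big(\phi_\varepsilon*\sum_j(I-A_j)\sigma_j^\tau\Big).$$
As $\tau\to\infty$, the first term on the right tends to zero at every $x$ with $B(x,\varepsilon)\subset O$. By (16), the second has weak $L^1$ norm at most $C\|f\|_1$. Letting $\tau\to\infty$ and then $\varepsilon\to0$ gives
$$\Big\|1_O\nabla^2\sum_jv_j\Big\|_{1,\infty}\le C\|f\|_1 .$$
Together with (18) and the bound on $|O^c|$, this bounds the level set at height $\lambda$ by $C\|f\|_1/\lambda$. This proves (17).

**Lower bound.** Now let $k$ denote the order of the tensor. It suffices to treat $n>k$, since the norm is positive in the finitely many other dimensions. The kernel of $(-\Delta)^{-k/2}$ is
$$c_{n,k}|x|^{k-n},\qquad c_{n,k}=\frac{\Gamma((n-k)/2)}{2^k\pi^{n/2}\Gamma(k/2)} .$$
The norm of its $k$-th gradient is at least the modulus of its $k$-th radial derivative, which is $c_{n,k}(n-k)\cdots(n-1)|x|^{-n}$. Also $\||x|^{-n}\|_{1,\infty}=\pi^{n/2}/\Gamma(n/2+1)$. Testing on an approximate identity shows that the weak type norm is at least
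$$\frac{(n-k)\cdots(n-1)\,\Gamma((n-k)/2)}{2^k\,\Gamma(k/2)\,\Gamma(n/2+1)}\ge c_kn^{k/2-1}.\qquad∎$$

## 6. Proof of Theorem C

Write $L=\mathcal L_\nu=L_1+L_2$, where $L_1$ acts in the $d\le k$ variables with $\alpha_i\ne0$. We use two results of Bui and Duong [BD, Propositions 3.2, 3.9 and 5.3], in dimension $d$ only:

- $\delta^\alpha L_1^{-k/2}$ is bounded on $L^2$;
- the kernel of $\delta^\alpha e^{-tL_1}$ is bounded in modulus by $Ct^{-(d+k)/2}e^{-|x-y|^2/(ct)}$.

Since $L_1$ and $L_2$ commute and are nonnegative, $\|R\|_{2\to2}\le\|\delta^\alpha L_1^{-k/2}\|_{2\to2}$. This bound is independent of $n$ in both parts of the theorem.

**Part 1.** The one-dimensional heat kernel with parameter $a$ is
$$\frac{\sqrt{xy}}{\sinh2t}\,e^{-\frac12(x^2+y^2)\coth2t}\,I_a\Big(\frac{xy}{\sinh2t}\Big).$$
For $a\ge\frac12$ we have $I_a\le I_{1/2}\le I_{-1/2}$. For $a=-\frac12$, this is the harmonic oscillator kernel on even functions, which is at most the Neumann heat kernel on $(0,\infty)$. Hence $e^{-tL_1}$ and $e^{-tL_2}$ are positive contraction semigroups (compare [NS]). Moreover $e^{-tL_1}\le\mathcal N_t$, the Neumann heat semigroup on $(0,\infty)^d$.

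Gaussian upper bounds for a self-adjoint semigroup pass to its time derivative [O1, Chapter 6]. Write $\delta^\alpha L_1e^{-tL_1}=(\delta^\alpha e^{-tL_1/2})(L_1e^{-tL_1/2})$. It follows that, for some $\kappa\ge1$,
$$t^{k/2}|\delta^\alpha e^{-tL_1}(x,y)|+t^{k/2+1}|\delta^\alpha L_1e^{-tL_1}(x,y)|\le C\mathcal N_{\kappa t}(x,y).\tag{20}$$

Use the resolvent chain (7) of the modified operator $L'=\kappa L_1+L_2$. Its semigroup is dominated by $\tilde T_t=\mathcal N_{\kappa t}\otimes e^{-tL_2}$. So $|S_jh|\le\tilde S_j|h|$ for $|j|\le N$, where
$$\tilde S_j=\tfrac12I+\tfrac12\int_0^\infty e^{-t}\tilde T_{2^jt}\,dt .$$
With $\chi$ as in Section 3, put
$$\varphi(s)=\frac{s^{k/2+1}}{\Gamma(k/2+1)}\int t^{k/2}\chi(t)e^{-ts}dt,\qquad\theta_j(t)=\frac{\big(t^{k/2}\chi(2^{-j}t)\big)'}{\Gamma(k/2+1)} .$$
Then $\sum_j\varphi(2^js)=1$ for $s>0$, and $R\varphi(2^jL)=\int\theta_j(t)\,\delta^\alpha e^{-tL}dt$.

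Define $K_j=R\varphi(2^jL)(I+2^{j-1}L')$. Then $\sum_{|j|\le N}K_jU_{j-1}\to R$ strongly. Since $L'=L+(\kappa-1)L_1$, integration by parts gives
$$K_j=\int(\theta_j+2^{j-1}\theta_j')\,\delta^\alpha e^{-tL}dt+2^{j-1}(\kappa-1)\int\theta_j\,\delta^\alpha L_1e^{-tL}dt .$$
By (20),
$$|K_jh|\le C2^{-j}\int_{2^{j-1}}^{2^{j+1}}\tilde T_t|h|\,dt\le C\tilde S_j|h| .$$
So (D1) holds.

The operators $L$, $L'$ and $S_j$ are diagonal in the Laguerre basis, and $L\le L'\le\kappa L$. Also $|\varphi(s)|\le Cs^{k/2+1}e^{-s/2}$ and $I-S_j^2\ge c\min(1,2^jL)$. Thus $K_j=R\Phi_j(I-S_j^2)^{1/2}$ with $\Phi_j$ diagonal. At an eigenvalue $s$ of $2^jL$, the corresponding entries of $\Phi_j$ are at most $C\min(s,1/s)$ in modulus. These bounds are uniformly square summable in $j$, which gives (5). Corollary 2 proves part 1.

**Part 2.** The potential $V(x)=x^2+(a^2-\frac14)x^{-2}$ is negative near $0$. Choose $0\le h\in C_c^\infty(0,\infty)$ with $\int h=1$, supported where $V<0$. Choose $g\in C_c^\infty(0,\infty)$ with $0\le g\le1$ and $g=1$ near the support of $h$.

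The function $\Upsilon(t)=\langle e^{-t\mathcal L_a}h,g\rangle$ is nonnegative, with $\Upsilon(0)=1$ and $\Upsilon'(0)=-\int Vh>0$. So $\Upsilon\ge1+2\epsilon$ on some interval, for some $\epsilon>0$. Fix $p\in(1,2)$ so close to $1$ that $\|h\|_p\|g\|_{p'}\le1+\epsilon$.

The Laguerre eigenfunctions of $L_1$ have the form $u_0Q$, where $u_0$ is the ground state and $Q$ is a polynomial. Moreover $\delta^\alpha(u_0Q)=u_0\,\partial^\alpha Q$. So there is an eigenfunction $u$, with eigenvalue $\Lambda>0$, such that $\delta^\alpha u\ne0$. Then
$$R(u\otimes h^{\otimes(n-d)})=\delta^\alpha u\otimes(\Lambda+L_2)^{-k/2}h^{\otimes(n-d)},$$
and
$$\big\langle(\Lambda+L_2)^{-k/2}h^{\otimes(n-d)},g^{\otimes(n-d)}\big\rangle=\frac1{\Gamma(k/2)}\int_0^\infty t^{k/2-1}e^{-\Lambda t}\Upsilon(t)^{n-d}dt\ge c(1+2\epsilon)^{n-d}.$$
Hence $\|R\|_{p\to p}\ge c\big(\frac{1+2\epsilon}{1+\epsilon}\big)^{n-d}$. The Marcinkiewicz theorem gives
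$$\|R\|_{p\to p}\le C_p\|R\|_{L^1\to L^{1,\infty}}^{2/p-1}\|R\|_{2\to2}^{2-2/p}.$$
The $L^2$ norm is bounded independently of $n$, so the weak type norm grows at least exponentially. ∎

## References

[B] T. A. Bui, *Weighted norm inequalities of higher-order Riesz transforms associated with Laguerre expansions*, arXiv:2504.10895.

[BD] T. A. Bui, X. T. Duong, *Hardy spaces and Campanato spaces associated with Laguerre expansions and higher order Riesz transforms*, arXiv:2504.09867.

[BDLW] T. A. Bui, X. T. Duong, J. Li, B. D. Wick, *Functional calculus of operators with heat kernel bounds on non-doubling manifolds with ends*, Indiana Univ. Math. J. 69 (2020).

[BHV1] R. Bañuelos, M. Hormozi, A. Volberg, *On the sharp weak-type inequality for Riesz transforms*, arXiv:2611.11788.

[BHV2] R. Bañuelos, M. Hormozi, A. Volberg, *The Brézis–Strauss decomposition and its applications*, arXiv:2612.06870.

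[CD] A. Carbonaro, O. Dragičević, *Functional calculus for generators of symmetric contraction semigroups*, Duke Math. J. 166 (2017).

[CJLL] R. Chen, R. Jiang, B. Li, H.-Q. Li, *The Coulhon–Duong conjecture for the Riesz transform on complete Riemannian manifolds*, arXiv:2609.23503.

[CO] R. V. Chacon, D. S. Ornstein, *A general ergodic theorem*, Illinois J. Math. 4 (1960).

[Co] M. Cowling, *Harmonic analysis on semigroups*, Ann. of Math. 117 (1983).

[CW] R. R. Coifman, G. Weiss, *Transference Methods in Analysis*, AMS, 1977.

[DM] X. T. Duong, A. McIntosh, *Singular integral operators with non-smooth kernels on irregular domains*, Rev. Mat. Iberoam. 15 (1999).

[DRo] X. T. Duong, D. W. Robinson, *Semigroup kernels, Poisson bounds, and holomorphic functional calculus*, J. Funct. Anal. 142 (1996).

[DRu] J. Duoandikoetxea, J. L. Rubio de Francia, *Estimations indépendantes de la dimension pour les transformées de Riesz*, C. R. Acad. Sci. Paris 300 (1985).

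[DS] N. Dunford, J. T. Schwartz, *Linear Operators, Part I*, Interscience, 1958.

[G] R. F. Gundy, *A decomposition for $L^1$-bounded martingales*, Ann. Math. Statist. 39 (1968).

[GMST] J. García-Cuerva, G. Mauceri, P. Sjögren, J. L. Torrea, *Spectral multipliers for the Ornstein–Uhlenbeck semigroup*, J. Anal. Math. 78 (1999).

[J] P. Janakiraman, *Weak-type estimates for singular integrals and the Riesz transform*, Indiana Univ. Math. J. 53 (2004).

[KWZ] M. Kucharski, B. Wróbel, J. Zienkiewicz, *Dimension-free $L^p$ estimates for higher order maximal Riesz transforms in terms of the Riesz transforms*, arXiv preprint, 2023.

[LLL] B. Li, J. Li, J. Li, *A geometry-independent endpoint estimate for the Littlewood–Paley $g$-function generated by the Poisson semigroup*, arXiv:2610.21847.

[NS] A. Nowak, K. Stempak, *On $L^p$-contractivity of Laguerre semigroups*, Illinois J. Math. 56 (2012).

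[O1] E. M. Ouhabaz, *Analysis of Heat Equations on Domains*, Princeton, 2005.

[O2] E. M. Ouhabaz, *Weak type (1,1) estimates for Riesz transforms of elliptic operators and magnetic Schrödinger operators*, arXiv:2610.19469.

[OSS] Y. Ouyang, D. Spector, C. B. Stockdale, *A dimension-free weak-type (1,1) bound for the vector Riesz transform on $\mathbb R^n$*, arXiv:2608.18068.

[R] H. Rost, *The stopping distributions of a Markov process*, Invent. Math. 14 (1971).

[S1] E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton, 1970.

[S2] E. M. Stein, *Problems in harmonic analysis related to curvature and oscillatory integrals*, Proc. ICM, Berkeley, 1986.

[W] B. Wróbel, *Dimension-free $L^p$ estimates for vectors of Riesz transforms associated with orthogonal expansions*, arXiv:1701.01889.
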